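\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
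\DeclareMathOperator*{\Res}{Res}

\title{Spectral Moment Formulae for $GL(2n+1)\times GL(n+1)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kwan proved a Motohashi-type identity for the first moment of $GL(3)\times GL(2)$ $L$-functions. We extend it to every rank. For a cuspidal representation $\Pi$ of $GL(2n+1)$ over a number field, the first moment of $L(s,\Pi\times\pi)$ over the $GL(n+1)$ spectrum is shown to equal a moment of $L(s_0,\wt\Pi\times\sigma)$ times a Hecke $L$-function over the $GL(n)$ spectrum, plus two polar terms. The identity holds for all $s\in\C$, with arbitrary ramification and no temperedness assumption. Over every local field we write the kernel of the weight transform as an integral of three $\gamma$-factors, and we prove that the transform is an isometry. As an application, we obtain square-root cancellation in a root-number-twisted first moment of degree $(2n+1)(n+1)$.
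\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Motohashi's formula \cite{Mo} equates a cubic moment of $GL(2)$ $L$-functions with a fourth moment of the $\zeta$-function. It is the structure behind the Weyl-type bound of Conrey--Iwaniec \cite{CI}. Kwan \cite{Kw1} proved its cuspidal counterpart. For a cuspidal representation $\Pi$ of $GL(3)$ over $\Q$, spherical of level one and tempered at $\infty$, and for $\frac14+\frac1{200}<\re s<\frac34$, his theorem reads
\begin{equation}\label{kwan}
\sum_{\pi:\ PGL(2)}L(s,\Pi\times\pi)\ =\ L(2s,\wt\Pi)+L(2s-1,\wt\Pi)+\int_{(1/2)}L(s_0,\wt\Pi)\,\zeta(2s-s_0)\,\frac{ds_0}{2\pi i},
\end{equation}
where we have left out the weights and the continuous spectrum.

Much is now known in this rank. Kwan \cite{Kw2,Kw3} treated Eisenstein series and twists. Humphries--Khan \cite{HK} and Ganguly--Humphries--Lin--Nunes \cite{GHLN} proved versions by classical summation formulae. Wu \cite{Wu} allowed number fields and general test vectors, and determined the local weight transform for tempered $\Pi$. Yang \cite{Ya} covered cuspidal and Eisenstein $\Pi$ over number fields.

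In higher rank, Jana--Nunes \cite{JN} and Miao \cite{Mi} proved a reciprocity formula for the product of a $GL(n+1)\times GL(n)$ and a $GL(n)\times GL(n-1)$ $L$-function. Dobrowolski--Jana--Nunes \cite{DJN} found a partial one for a second moment on $GL(n)\times GL(n)$. These concern products of two $L$-functions. To our knowledge, \eqref{kwan} has not been extended to any larger spectrum, a direction proposed in \cite{Kw1}. We give such an extension here.

\subsection{Main Results}

Put $m=n+1$ and $N=2n+1$, where $n\ge1$. Let $G_r=GL(r)$, and let $U_r$ be its upper triangular unipotent subgroup. Let $F$ be a number field and $\psi$ the standard character of $F\bs\A$. Central characters are written $\omega_\Pi,\omega_\pi,\omega_\sigma$.

We first define the weights at a place $v$. Let $\pi$ be a generic irreducible unitary representation of $G_r(F_v)$. For a function $f$ with $f(ug)=\psi(u)f(g)$ $(u\in U_r)$, put
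\begin{equation}\label{bessel}
f_\pi:=\sum_{W'}\Big(\int_{U_r\bs G_r}fW'\Big)\overline{W'},\qquad J_\pi(f):=f_\pi(1),
\end{equation}
where $W'$ runs over an orthonormal basis of the Whittaker model $\cW(\pi,\psi^{-1})$. Given a local component $\Pi_v$ of a unitary cuspidal representation of $G_N$ and $W\in\cW(\Pi_v,\psi)$, define
\begin{equation}\label{Hdef}
H_v(\pi;s):=J_\pi\Big(W\sm{g&\\&I_n}|\det g|^{s-\frac n2}\Big),\qquad
\lambda_{\sigma,s_0}(W):=J_{\wt\sigma}\Big(W\sm{I_m&\\&h}|\det h|^{\frac m2-s_0}\Big)
\end{equation}
for $\pi$ on $G_m$ and $\sigma$ on $G_n$, by meromorphic continuation if necessary. In blocks of sizes $(1,n,n)$, let
\begin{equation}\label{tYY}
t(x)=\sm{1&&\\&I&\\&-xI&I},\qquad Y=\Big\{\sm{1&&\\&I&\\&y&I}\Big\},\qquad Y'=\Big\{\sm{1&&\\&I&y'\\&&I}\Big\}.
\end{equation}
Here $y$ is strictly upper triangular, and $y'$ is lower triangular with first column zero. We use the same letters for the elements of $Y$ and $Y'$. The group $G_N$ acts on $W$ by right translation. For a unitary character $\omega$, set
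\[
s_1:=ms-ns_0,\qquad \chi_\sigma:=\omega\,\omega_\Pi\,\omega_\sigma^{-1},
\]
\begin{equation}\label{dualdef}
\Phi_v(x;\sigma,s_0):=\int_{Y'}\int_Y\lambda_{\sigma,s_0}\big(y\,t(x)\,y'W\big)\,dy\,dy',\qquad
H^\vee_v(\sigma;s_0,s):=\int_{F_v^\times}\Phi_v(x;\sigma,s_0)\chi_\sigma(x)|x|^{s_1}\,d^\times x.
\end{equation}
We will see that $\Phi_v$ is a Schwartz function of $x\in F_v$. Note that $s=s_0=\frac12$ gives $s_1=\frac12$.

\begin{thm}\label{main}
Let
\begin{itemize}
\item $\Pi$ be a unitary cuspidal representation of $G_{2n+1}(\A)$, and $\omega$ a unitary Hecke character;
\item $S$ be a finite set of places containing the archimedean ones and those where $\Pi$, $\omega$ or $\psi$ ramifies, and $\rho:=\Res_{s=1}\zeta_F^S(s)$;
\item $W_v\in\cW(\Pi_v,\psi)$ be arbitrary for $v\in S$, and $H,\Phi,H^\vee$ be the products over $S$ of the resulting weights;
\item $\pi$ and $\sigma$ run over the generic unitary automorphic spectra of $G_{n+1}$ and $G_n$, unramified outside $S$, with the measures and the weight $\cL$ of Section \ref{specsec}. (For cuspidal $\pi$, $\cL(\pi)=L^S(1,\pi,\mathrm{Ad})$.)
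\end{itemize}
Then for every $s\in\C$ and every $s_0$ with $0<\re s_1<1$, we have
\begin{align}\label{mainid}
\int_{\omega_\pi=\omega}\frac{L^S(s,\Pi\times\pi)}{\cL(\pi)}H(\pi;s)\,d_\omega\pi
\ =\ &\int_{\omega_\sigma=\omega\omega_\Pi}\frac{L^S(\frac{ms}n,\wt\Pi\times\sigma)}{\cL(\sigma)}\,\Phi\big(0;\sigma,\tfrac{ms}n\big)\,d_{\omega\omega_\Pi}\sigma\nonumber\\
&+\int_{\omega_\sigma=\omega\omega_\Pi}\frac{L^S(\frac{ms-1}n,\wt\Pi\times\sigma)}{\cL(\sigma)}\,H^\vee\big(\sigma;\tfrac{ms-1}n,s\big)\,d_{\omega\omega_\Pi}\sigma\nonumber\\
&+\frac1\rho\int\frac{L^S(s_0,\wt\Pi\times\sigma)\,L^S(s_1,\chi_\sigma)}{\cL(\sigma)}\,H^\vee(\sigma;s_0,s)\,d\sigma .
\end{align}
If $\re s_1>1$, the identity holds with the second term on the right deleted. All the integrals converge absolutely.
\end{thm}

Any poles of the weights in \eqref{mainid} are cancelled by zeros of the accompanying Rankin--Selberg $L$-functions. For $n=1$, the three terms on the right are those of \eqref{kwan}. By the theory of the Kirillov model (Section \ref{whitsec}), for a given $s$ the weight $H_v$ can be taken to be $\pi\mapsto J_\pi(f)$ for any $f\in C_c^\infty(U_m\bs G_m,\psi)$. These are the weights of the Kuznetsov formula.

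The next theorem removes the test vector from the description of $H_v^\vee$. We write $\wh G_r$ for the tempered dual of $G_r(F_v)$ with its Plancherel measure, and $\theta(\cdot)\in[0,\frac12)$ for the exponent of non-temperedness.

\begin{thm}\label{kernel}
Let $\sigma$ be a generic irreducible unitary representation of $G_n(F_v)$. Suppose that $\re s_1>0$ and that $\kappa\in\R$ satisfies
\begin{equation}\label{range}
\theta(\Pi_v)<\re s<\kappa<1-\theta(\Pi_v),\qquad \theta(\sigma)<\kappa+\re s_0-1<1-\theta(\sigma).
\end{equation}
Then
\[
H_v^\vee(\sigma;s_0,s)=\int_{\pi\in\wh G_{m},\ \omega_\pi=\omega}H_v(\pi;s)\,\cK(\pi,\sigma)\,d_\omega\pi,
\]
where
\begin{equation}\label{Kdef}
\cK(\pi,\sigma):=\int_{\wh G_n}\frac{\gamma(\kappa,\Pi_v\times\tau,\psi)}{\gamma(\kappa-s,\wt\pi\times\tau,\psi)\,\gamma(\kappa+s_0-1,\sigma\times\tau,\psi)}\,d\tau .
\end{equation}
The double integral converges absolutely.
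\end{thm}

At an archimedean place, \eqref{Kdef} is a sum of Mellin--Barnes integrals of dimension at most $n$. At $s=s_0=\frac12$, a suitable $\kappa$ exists when $\theta(\Pi_v)+\theta(\sigma)<\frac12$, in particular when either representation is tempered. See Remark \ref{nontemp} for the remaining case. The mean square of the dual weight can also be computed exactly.

\begin{thm}\label{isom}
For every place $v$, every $W\in\cW(\Pi_v,\psi)$ and every unitary $\omega$,
\[
\int_{\wh G_n}\big|H_v^\vee(\sigma;\tfrac12,\tfrac12)\big|^2\,d\sigma=\int_{\pi\in\wh G_m,\ \omega_\pi=\omega}\big|H_v(\pi;\tfrac12)\big|^2\,d_\omega\pi .
\]
\end{thm}

We give one application. In it, $L$ and $\cL$ are formed with all finite primes.

\begin{cor}\label{cor}
Let $F=\Q$, let $\Pi$ be unramified at all finite primes with $\omega_\Pi=1$, and fix $W_\infty$ and $s$. Let $\omega$ be a Hecke character of finite order and conductor $q>1$. Put $\varepsilon(\pi):=\prod_{p\mid q}\varepsilon(\frac12,\pi_p,\psi_p^{-1})$. Then for $\re s_1>1$,
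\begin{equation}\label{corid}
\int\limits_{\substack{\omega_\pi=\omega\\ \mathrm{cond}(\pi)=q}}\frac{L(s,\Pi\times\pi)}{\varepsilon(\pi)^{n+1}\cL(\pi)}H_\infty(\pi;s)\,d_\omega\pi
=\frac{q^{n/2}}{\varepsilon(\omega)}\int\limits_{\mathrm{cond}(\sigma)=1}\frac{L(s_0,\wt\Pi\times\sigma)L(s_1,\chi_\sigma)}{\cL(\sigma)}H_\infty^\vee(\sigma;s_0,s)\,d\sigma .
\end{equation}
In particular, the left side is $O_{\Pi,W_\infty,s}(q^{n/2})$.
\end{cor}

The size of this family is measured by the index of $\Gamma_0(q)$ in $SL_{n+1}(\Z)$, which is $q^{n+o(1)}$. The bound therefore expresses square-root cancellation.

\section{Outline}

Section \ref{sketch} describes the idea and its sources, and Section \ref{prel} lists the standard results we use. The basic identity of periods is proved in Section \ref{basic}. In Section \ref{dual} we expand both of its sides spectrally, which gives Theorem \ref{main}, and we record the analogue for $GL(2n)\times GL(n)$. Theorems \ref{kernel} and \ref{isom} are proved in Section \ref{expl}, and Corollary \ref{cor} in Section \ref{appl}. Section \ref{notes} says what is left open.

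\section{Informal Sketch and Discussion}\label{sketch}

As in \cite{Kw1}, the moment is a unipotent period of a cusp form on $G_N$, integrated over the centre of $G_m$. In our setting the character of this period is attached to a nilpotent matrix with Jordan blocks of sizes $m$ and $N-m$. The period giving the first moment over $G_{N-m}$ is attached to the same matrix. When $N=2m-1$, the two unipotent groups differ in dimension by exactly one.

We pass from one period to the other by exchanging roots and making a single Fourier expansion. The terms of that expansion are the translates of one period by $t(\xi)$, $\xi\in F$. So the sum over $\xi$ and the integral over the centre combine into a Tate integral, and this produces the Hecke $L$-function. Since the summand is a Schwartz function of $\xi$, no contour has to be shifted. This is why all $s$ can be treated at once.

Root exchange goes back to Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS2} and was made systematic by Ginzburg--Rallis--Soudry \cite[\S7.1]{GRS}. Our choice of ranks was suggested by a duality of gauge theories, between $SU(n+1)$ with $2n+1$ flavours and $U(n)$ with $2n+1$ flavours and a determinant hypermultiplet; see Dey \cite[\S4.1]{De}, which builds on Gaiotto--Witten \cite{GW}. That duality plays no part in the proofs.

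Locally, we factor the weight transform into a Bruhat-cell integral, the functional equation of $\Pi_v$, and multiplication by an additive character. For $n=1$ this factorization is due to Wu \cite{Wu}. Transforms for $GL(2)$ moments are expressed through $\gamma$-factors in \cite{HK} and \cite{BJN}.

\section{Preliminary}\label{prel}

\subsection{Notations and Conventions}

We write $[G]=G(F)\bs G(\A)$, $K^S=\prod_{v\notin S}G_r(\mathfrak o_v)$, and $\psi(u)=\psi(\sum u_{i,i+1})$ on $U_r$. All vectors are smooth. Each $F_v$ has its self-dual measure, and unipotent groups have the product measure. For $v\in S$, and in all local statements, we take $dg=|\det g|^{-r}\prod dg_{ij}$. For $v\notin S$, the group $G_r(\mathfrak o_v)$ has volume one. Thus $\vol(F^\times\bs\A^1)=\rho$.

Let $k=F_v$. We use $e_i$ for the standard row or column vectors. Let $P_r$ be the stabilizer of the row $e_r$, and $Q_r$ that of the column $e_1$. We identify $U_r\bs P_r$ and $U_r\bs Q_r$ with $U_{r-1}\bs G_{r-1}$ via $\diag(g,1)$ and $\diag(1,g)$. Choose $g_\eta,g^\eta$ with $e_rg_\eta=\eta$ and $(g^\eta)^{-1}e_1=\eta$. Then
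\begin{equation}\label{fibre}
\int_{U_r\bs G_r}f=\int_{k^r}\int_{U_r\bs P_r}f(pg_\eta)\,|\det pg_\eta|^{-1}dp\,d\eta=\int_{k^r}\int_{U_r\bs Q_r}f(qg^\eta)\,|\det qg^\eta|\,dq\,d\eta .
\end{equation}
Finally, $g^\iota:=w_r\,{}^tg^{-1}w_r$, where $w_r$ is the antidiagonal permutation matrix.

\subsection{Whittaker Functions \& Transforms}\label{whitsec}

A generic irreducible unitary $\pi$ of $G_r(k)$ is induced from twists $\delta_i|\det|^{\nu_i}$ of unitary discrete series, with $\nu_i\in\R$ and $\theta(\pi):=\max|\nu_i|<\frac12$. Its Whittaker model has the invariant norm $\|W\|^2=\int_{U_r\bs P_r}|W|^2$. The restrictions of its Whittaker functions to $P_r$ include all of $C_c^\infty(U_r\bs P_r,\psi)$, by \cite{GK} and \cite[Proposition 5]{J2}. Applying $\iota$ gives the same for $Q_r$.

For diagonal $a$ and $k_0$ in the maximal compact subgroup, one has \cite[\S2.5]{BP1}
\begin{equation}\label{gauge}
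W(ak_0)\ll_{A,\epsilon}\delta^{1/2}(a)\prod_{i<r}\Big|\frac{a_i}{a_{i+1}}\Big|^{-\theta(\pi)\min(i,r-i)-\epsilon}\Big(1+\Big|\frac{a_i}{a_{i+1}}\Big|\Big)^{-A},
\end{equation}
where $\delta$ is the modulus character and the implied constant is a continuous seminorm of $W$.

Call a $(U_r,\psi)$-equivariant function $f$ \emph{tame} if it is smooth (uniformly so at finite places) and, for some $\epsilon>0$, all of its right derivatives are
\[
\ll_A\ \delta^{1/2}(a)\,\big(\max_i|a_i|^{\pm1}\big)^{-\epsilon}\prod_{i<r}(1+|a_i/a_{i+1}|)^{-A}.
\]
Let $C(\pi)$ be the analytic conductor. We use the Whittaker--Plancherel theorem in the following form; see \cite[Chapter 15]{Wa} and \cite[\S\S2.13--2.14]{BP2}. For tame $f$,
\begin{equation}\label{planch}
f=\int_{\wh G_r}f_\pi\,d\pi,\qquad \int_{U_r\bs G_r}|f|^2=\int_{\wh G_r}\|f_\pi\|^2\,d\pi .
\end{equation}
Here $f_\pi\in\cW(\wt\pi,\psi)$ is continuous in $\pi$. It satisfies \eqref{gauge} with implied constant $O_B(C(\pi)^{-B})$ for every $B$, continuously in $f$. We disintegrate $d\pi=d_\omega\pi\,d\omega$ over the central character, with $d\omega$ dual to $d^\times x$.

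\subsection{Local Functional Equations}

We recall the results of \cite{JPSS2,J1}. A local Rankin--Selberg integral divided by its $L$-factor is entire in $s$, and is a continuous bilinear form in the two Whittaker functions. In particular, the vectors $f_\pi$ implicit in \eqref{Hdef} are smooth and depend continuously on $W$.

Let $W\in\cW(\pi,\psi)$ on $G_d$ and $W'\in\cW(\tau,\psi^{-1})$ on $G_r$. Suppose first that $r<d$ and $j+j'=d-r-1$. Let $\bar n_j(x)$ be the identity matrix plus a block $x$ in rows $r+1,\dots,r+j$ and the first $r$ columns. Let $\bar n'_{j'}(x')$ be the identity plus a block $x'$ in the last $r$ rows and columns $d-r-j'+1,\dots,d-r$. Put $w_{d,r}=\sm{0&I_{d-r}\\I_r&0}$. After the substitution $h=w_r\,{}^tg^{-1}$ in the dual integral, the functional equation reads
\begin{align}\label{FE}
&\iint W\big(\sm{I&\\&h}\bar n'_{j'}(x')w_{d,r}\big)W'(h)|\det h|^{s-1+\frac{d-r}2}\,dx'\,dh\nonumber\\
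&\qquad\qquad=\omega_\tau(-1)^{d-1}\gamma(s,\pi\times\tau,\psi)\iint W\big(\sm{h&\\&I}\bar n_j(x)\big)W'(h)|\det h|^{s-\frac{d-r}2}\,dx\,dh ,
\end{align}
with $h\in U_r\bs G_r$. For $d=r$, a Schwartz function $\phi$ on $k^r$, and $\wh\phi(\eta)=\int\phi(x)\psi(x\eta)dx$, it reads
\begin{equation}\label{FE2}
\int W(h)W'(h)\wh\phi(h^{-1}e_1)|\det h|^{s-1}dh=\omega_\tau(-1)^{r-1}\gamma(s,\pi\times\tau,\psi)\int W(h)W'(h)\phi(e_rh)|\det h|^sdh .
\end{equation}
Since $|\gamma(\frac12,\pi\times\tau,\psi)|=1$ for unitary $\pi$ and $\tau$, the case $d=r+1$ of \eqref{FE} and \eqref{planch} show that $\|W\|^2$ also equals $\int_{U_d\bs Q_d}|W|^2$. Hence $f_\pi$ is characterized by either of the identities
\begin{equation}\label{char}
\int_{U_r\bs G_r}fW'=\int_{U_r\bs P_r}f_\pi W'=\int_{U_r\bs Q_r}f_\pi W'\qquad(W'\in\cW(\pi,\psi^{-1})).
\end{equation}

\subsection{Spectral Expansion}\label{specsec}

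The generic unitary automorphic spectrum of $G_r$ consists of the representations
$\pi=\pi_1|\det|^{it_1}\boxplus\dots\boxplus\pi_l|\det|^{it_l}$, with $\pi_j$ unitary cuspidal and $t_j\in\R$. Put
\[
\int d\pi:=\sum_l\frac1{l!}\sum_{(\pi_1,\dots,\pi_l)}\int_{\R^l}\frac{dt_1\cdots dt_l}{(2\pi)^l},\qquad
\cL(\pi):=\rho^{-1}\lim_{s\to1}(s-1)^lL^S(s,\pi\times\wt\pi).
\]
The $\pi_j$ are unramified outside $S$ and are taken modulo twists by $|\det|^{it}$. Again we write $d\pi=d_\omega\pi\,d\omega$, where $d\omega$ is the measure just defined for $r=1$. A cuspidal $\pi$ then has $d_\omega$-mass $1/r$.

For $W'\in\cW(\pi_S,\psi^{-1})$, let $E(W')$ be the cusp form or Eisenstein series whose Whittaker function is $W'$ times the normalized spherical function outside $S$. For a $K^S$-invariant Schwartz function $f$ on $[G_r]$, define $\cJ_\pi(f)$ as in \eqref{bessel}, with $\int_{[G_r]}fE(W')$ in place of $\int fW'$.

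\begin{prop}\label{spec}
For such $f$,
\begin{align}
\int_{[U_r]}f(u)\psi^{-1}(u)\,du&=\frac1\rho\int\cJ_\pi(f)\,\frac{d\pi}{\cL(\pi)},\label{spec1}\\
\int_{[G_1]}\int_{[U_r]}f(uz)\psi^{-1}(u)\omega(z)\,du\,d^\times z&=\int_{\omega_\pi=\omega}\cJ_\pi(f)\,\frac{d_\omega\pi}{\cL(\pi)}.\label{spec2}
\end{align}
In both cases, the $L^1$-norm of the spectral integrand is bounded by a continuous seminorm of $f$.
\end{prop}

\begin{proof}
By \cite[Lemma 4.1]{Ar}, we may write $f=R(\phi_1)Df+R(\phi_2)f$. Here $R$ is right convolution, $D$ is a differential operator, and the $\phi_i$ are compactly supported and as differentiable as we wish. These data depend only on the level of $f$. The Whittaker coefficient of $R(\phi_i)f'$ is the inner product of $f'$ with a bounded, compactly supported Poincar\'e series. We apply the Parseval formula for $L^2([G_r])$ to these two inner products. The Cauchy--Schwarz inequality gives the $L^1$-bound.

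The Poincar\'e series are orthogonal to non-generic representations. By \cite{MW}, only the $\pi$ listed above remain. In the inner product used in the Parseval formula,
\[
\|E(W')\|^2=\rho\,\cL(\pi)\|W'\|^2 .
\]
For cusp forms, this is the residue of the Rankin--Selberg integral at $s=1$ \cite[\S4]{JS}. For Eisenstein series it follows from the cuspidal case, the Casselman--Shalika formula, and the unitarity of the Jacquet integral \cite[Appendix A]{FLO}; compare \cite[Lemma 4.1]{JN}. This proves \eqref{spec1}. For \eqref{spec2}, apply the same argument to $\int f(gz)\omega(z)d^\times z$ in the $L^2$-space with central character $\omega^{-1}$.
\end{proof}

\section{Basic Identity for the Dual Moment}\label{basic}

In Sections \ref{exsec} and \ref{decsec}, the integer $N$ need not be odd.

\subsection{Exchange of Roots}\label{exsec}

Split $\{1,\dots,N\}$ into two increasing sequences $C=(c_1,\dots,c_r)$ and $D=(d_1,\dots,d_{N-r})$. A \emph{profile} is a sequence of integers $p=(p_1,\dots,p_r)$ with
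\[
0\le p_j\le N-r-1,\qquad p_{j+1}-p_j\in\{0,1\}.
\]
Let $V(C,p)$ consist of the matrices with ones on the diagonal whose other nonzero entries lie in the positions
\[
(c_j,c_l)\ \ (j<l),\qquad (d_i,d_l)\ \ (i<l),\qquad (d_i,c_j)\ \ (i\le p_j),\qquad (c_j,d_i)\ \ (i\ge p_j+2).
\]
These positions form a strict partial order in which nothing lies between $c_j$ and $c_{j+1}$, or between $d_i$ and $d_{i+1}$. So $V(C,p)$ is a unipotent group, and
\[
\psi(u):=\psi\Big(\sum u_{c_jc_{j+1}}+\sum u_{d_id_{i+1}}\Big)
\]
is a character of it. If $p_r-p_1\le1$, omitting the positions $(c_j,c_l)$ gives a subgroup $V^\circ(C,p)$. For constant $p$, this subgroup and its character are normalized by the copy $g\mapsto g_C$ of $G_r$ on the indices $C$. We denote a constant profile by its value. For any of these groups, put
\[
\cP_V(\varphi):=\int_{[V]}\varphi(u)\psi^{-1}(u)\,du\qquad(\varphi\in\Pi).
\]

Below, $\mathcal R$ is $F_v$, $F_S$ or $\A$, and $\Pi$ accordingly stands for $\Pi_v$, $\Pi^{K^S}$ or $\Pi$. A linear map $\ell$ on $\Pi$ is \emph{$V$-equivariant} if $\ell(u\varphi)=\psi(u)\ell(\varphi)$ for $u\in V(\mathcal R)$.

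\begin{lem}\label{exch}
Let $p,p'$ be profiles with $p\le p'$ or $p\ge p'$. Let $V=V(C,p)$ and $V'=V(C,p')$; for constant profiles we may instead take the groups $V^\circ$. Let $Z$ be the vector group on the positions that occur in $V$ but not in $V'$. Let $\ell$ be a continuous $V'$-equivariant map from $\Pi$ to a complete locally convex space.
\begin{enumerate}
\item[(a)] The function $y\mapsto\ell(y\varphi)$ on $Z(\mathcal R)$ is Schwartz--Bruhat and depends continuously on $\varphi$. If $\psi_v$ is unramified and $G_N(\mathfrak o_v)$ fixes $\varphi$, its support at $v$ lies in $Z(\mathfrak o_v)$.
\item[(b)] The map $\varphi\mapsto\int_{Z(\mathcal R)}\ell(y\varphi)\,dy$ is $V$-equivariant.
\item[(c)] We have $\cP_V(\varphi)=\int_{Z(\A)}\cP_{V'}(y\varphi)\,dy$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose $p\le p'$. The positions of $Z$ are $(c_j,d_{i+1})$ with $p_j<i\le p'_j$. Let $I+y\in Z$ have $y$ supported in the columns $d_l$ with $l\ge i+1$. Let $x$ be supported in the positions $(d_i,c_j)$ with $p_j<i\le p_j'$. Then $yx=0$, so
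\[
(I+y)(I+x)(I+y)^{-1}=I+x-xy\in V'.
\]
Therefore
\begin{equation}\label{tri}
\ell\big((I+y)(I+x)\varphi\big)=\psi\Big(-\sum_jx_{d_ic_j}\,y_{c_jd_{i+1}}\Big)\,\ell\big((I+y)\varphi\big).
\end{equation}
At a finite place, take $I+x$ in the stabilizer of $\varphi$. Then \eqref{tri} bounds the first column of $y$. We absorb this column into $\varphi$, which gives finitely many vectors, and repeat. In the unramified case each column is forced to be integral and $\varphi$ does not change.

At the archimedean places, fix a seminorm on the target. Moderate growth bounds $\ell((I+y)\varphi)$ by $(1+\|y\|)^B$ times a seminorm of $\varphi$. For general $y$, let $y_i$ be its column $d_{i+1}$, and $y_{<i}$ the earlier columns. Differentiating \eqref{tri} $A$ times in $x$, with $(I+y_{<i})\varphi$ in place of $\varphi$, gives the bound
\[
\ll_A\ (1+\|y\|)^B(1+\|y_{<i}\|)^{2A}(1+\|y_i\|)^{-A}.
\]
There is $c>0$, depending only on $N$, such that every $y$ has a column with $1+\|y_i\|\gg(1+\|y_{<i}\|)^2(1+\|y\|)^c$. This gives rapid decay. Derivatives in $y$ only change $\varphi$.

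If $p\ge p'$, the roles of $x$ and $y$ are reversed. We go through the rows of $x$ from the bottom, using $(I+x)(I+y)(I+x)^{-1}=I+y+xy$ for $x$ in the rows $d_l$ with $l\le i$ and $y$ in the column $d_{i+1}$.

(b), (c) Two comparable profiles are joined by a chain of profiles, each obtained from the last by raising one entry by one. Indeed, among the entries still to be raised, take those of least value and raise the last of them. Between constant profiles, this keeps $p_r-p_1\le1$. By (a) and Fubini's theorem, it suffices to treat a single step.

In that case $V=V_0Z$ and $V'=V_0X$, where $V_0=V\cap V'$, and $X,Z$ are the root groups of $(d_i,c_j)$ and $(c_j,d_{i+1})$ in some order. Having codimension one, $V_0$ is normal in both $V$ and $V'$. Both groups fix $\psi|_{V_0}$, since $\psi$ is a character of each. This proves (b).

The commutator of $x\in X$ and $y\in Z$ has entry $\pm xy$ at $(d_i,d_{i+1})$. By automorphy, the numbers $\cP_{V'}(\eta\varphi)$, $\eta\in Z(F)$, are thus the Fourier coefficients of $x\mapsto\cP_{V_0}(x\varphi)$ on $[X]$. Hence $\cP_{V_0}(\varphi)=\sum_\eta\cP_{V'}(\eta\varphi)$. Integrating over $[Z]$ gives (c).
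\end{proof}

\subsection{Rapid Decay}\label{decsec}

\begin{lem}\label{decay}
For $p=0$ and for $p=N-r-1$, the function $g\mapsto\cP_{V^\circ(C,p)}(g_C\varphi)$ is a Schwartz function on $[G_r]$, depending continuously on $\varphi$.
\end{lem}

\begin{proof}
Put $\alpha(g)=\max_e\|eg\|^{-1}$ and $\beta(g)=\max_e\|g^{-1}e\|^{-1}$, with $e$ running over nonzero rational rows and columns respectively. On a Siegel set these are $\asymp|a_r|^{-1}$ and $\asymp|a_1|$. So we must prove rapid decay in $\max(\alpha,\beta)$. A cusp form on $G_N$ is $O_A((\alpha\beta)^{-A})$.

The group $V^\circ(C,0)$ fixes the row $e_{d_{N-r}}$ and the columns $e_{c_j}$. For $u$ in this group, we get $\alpha(ug_C)\ge1$ and $\beta(ug_C)\ge\beta(g)$. So the function for $p=0$ is $O_A(\beta(g)^{-A})$. Likewise $V^\circ(C,N-r-1)$ fixes the column $e_{d_1}$ and the rows $e_{c_j}$, so the other function is $O_A(\alpha(g)^{-A})$.

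Let $V,V'$ be these two groups, in either order. By Lemma \ref{exch}(c),
\[
\cP_V(g_C\varphi)=|\det g|^{\pm(N-r-1)}\int_{Z(\A)}\cP_{V'}(g_Cy\varphi)\,dy .
\]
Apply Lemma \ref{exch}(a) to $\varphi\mapsto(g\mapsto\cP_{V'}(g_C\varphi))$, with values in the Fr\'echet space of continuous functions having the decay just proved for $V'$. It follows that the integral has the same decay. Since $|\det g|^{\pm1}\ll\max(\alpha,\beta)^r$, both functions decay rapidly in $\max(\alpha,\beta)$. Derivatives in $g$ only change $\varphi$.
\end{proof}

\subsection{Unipotent Integration}

Now let $N=2n+1$. Put $\mathsf A=(a_1,\dots,a_m)=(1,\dots,m)$ and $\mathsf B=(b_1,\dots,b_n)=(m+1,\dots,N)$, and set
\[
V_1=V(\mathsf A,0),\quad V_2=V(\mathsf A,(0,0,1,\dots,n-1)),\quad V_3=V(\mathsf B,(1,2,\dots,n)),\quad V_4=V(\mathsf B,n).
\]
The group $Z$ of Lemma \ref{exch} is $Y'$ for the pair $(V_1,V_2)$, and $Y$ for the pair $(V_3,V_4)$. The group $V_3$ is the unipotent radical of the parabolic with ordered blocks
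\[
\{a_1\},\ \{a_2,b_1\},\ \dots,\ \{a_{n+1},b_n\},
\]
and $V_2$ is its subgroup defined by $u_{a_1b_1}=0$. Write $z_{\mathsf A}=\diag(zI_m,I_n)$. This element normalizes each $V_i$ and its character.

\begin{prop}\label{key}
Let $\ell$ be a continuous $V_4$-equivariant map from $\Pi$ to a Fr\'echet space $\mathcal E$. Then
\[
(\cT\ell)(\varphi)(x):=\int_{Y'(\mathcal R)}\int_{Y(\mathcal R)}\ell\big(y\,t(x)\,y'\varphi\big)\,dy\,dy'
\]
defines a continuous $V_1$-equivariant map from $\Pi$ to the $\mathcal E$-valued Schwartz--Bruhat functions on $\mathcal R$. If $\mathcal R=\A$ and $\varphi$ is $K^S$-fixed, this function is $\prod_{v\notin S}1_{\mathfrak o_v}(x_v)$ times the same expression formed over $F_S$.

Moreover, for $z\in\A^\times$ and $\ell_z(\varphi):=\cP_{V_4}(z_{\mathsf A}\varphi)$, we have
\begin{equation}\label{basicid}
\cP_{V_1}(z_{\mathsf A}\varphi)=\sum_{\xi\in F}(\cT\ell_z)(\varphi)(\xi z).
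\end{equation}
\end{prop}

\begin{proof}
On $V_3$, the argument of $\psi$ is $u_{a_1a_2}$ plus the traces of the $2\times2$ blocks just above the block diagonal. The element $t(x)$ acts on every $\{a_{j+1},b_j\}$ by the same matrix $\sm{1&0\\-x&1}$. It therefore normalizes $V_3$, and
\begin{equation}\label{twist}
\psi\big(t(x)ut(x)^{-1}\big)=\psi(u)\,\psi(xu_{a_1b_1})\qquad(u\in V_3).
\end{equation}
By Lemma \ref{exch}, the map $\Lambda(\varphi)=\int_Y\ell(y\varphi)dy$ is $V_3$-equivariant. With $e(b):=I+bE_{a_1b_1}$, we obtain
\begin{equation}\label{heis}
\Lambda\big(t(x)e(b)\varphi\big)=\psi(bx)\Lambda\big(t(x)\varphi\big).
\end{equation}
As in Lemma \ref{exch}(a), it follows that $x\mapsto\Lambda(t(x)\varphi)$ is Schwartz--Bruhat, with integral support at unramified places. By \eqref{twist}, it is a $V_2$-equivariant function of $\varphi$. A second application of Lemma \ref{exch} proves the assertions about $\cT\ell$.

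By \eqref{twist} and automorphy, the numbers $\cP_{V_3}(t(\xi)\varphi)$ are the Fourier coefficients of $b\mapsto\cP_{V_2}(e(b)\varphi)$. So
\[
\cP_{V_2}(\varphi)=\sum_{\xi\in F}\cP_{V_3}(t(\xi)\varphi).
\]
Applying Lemma \ref{exch}(c) twice gives \eqref{basicid} for $z=1$. Next, $t(x)z_{\mathsf A}=z_{\mathsf A}t(zx)$. Conjugation by $z_{\mathsf A}$ scales $Y$ and $Y'$ by inverse factors, and both groups have dimension $n(n-1)/2$. Hence
\begin{equation}\label{centre}
(\cT\ell)(z_{\mathsf A}\varphi)(x)=\big(\cT(\ell\circ z_{\mathsf A})\big)(\varphi)(zx),
\end{equation}
which gives \eqref{basicid} in general.
\end{proof}

Locally, $\lambda_{\sigma,s_0}$ is $V_4$-equivariant and $\Phi_v=(\cT\lambda_{\sigma,s_0})(W)$. Thus \eqref{dualdef} is well defined for $\re s_1>0$.

\section{Structure of the Dual Side (Proof of Theorem \ref{main})}\label{dual}

\subsection{Calculation on the Spectral Side}

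Let $\varphi\in\Pi^{K^S}$ be the cusp form whose Whittaker function restricts to $\prod_{v\in S}W_v$ on $G_N(F_S)$. By Lemma \ref{decay}, the functions
\[
f(g)=\cP_{V^\circ(\mathsf A,0)}(g_{\mathsf A}\varphi)|\det g|^{s-\frac n2},\qquad f'(h)=\cP_{V^\circ(\mathsf B,n)}(h_{\mathsf B}\varphi)|\det h|^{\frac m2-s_0}
\]
are Schwartz on $[G_m]$ and $[G_n]$ for all $s$ and $s_0$.

The group $V^\circ(\mathsf A,0)$ is the unipotent radical of type $(m+1,1,\dots,1)$. So $\int fE(W')$ is the global Rankin--Selberg integral for $\Pi\times\pi$; see \cite{Co}. It is entire in $s$. For large $\re s$ it unfolds to an Euler product, since $E(W')$ has moderate growth. After applying $\iota$, the same holds for $f'$. Thus
\begin{equation}\label{unfold}
\cJ_\pi(f)=L^S(s,\Pi\times\pi)H(\pi;s),\qquad \cJ_{\wt\sigma}(f')=L^S(s_0,\wt\Pi\times\sigma)\prod_{v\in S}\lambda_{\sigma_v,s_0}(W_v).
\end{equation}
By \eqref{spec2}, the left side of \eqref{mainid} equals
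\[
\mathcal M:=\int_{[G_1]}\cP_{V_1}(z_{\mathsf A}\varphi)\,\omega(z)|z|^{m(s-\frac n2)}\,d^\times z .
\]

\subsection{The Three Dual Terms}

Put $\mathcal D(x,z)=(\cT\ell_z)(\varphi)(x)$. By Lemma \ref{decay}, the map $\varphi\mapsto(z\mapsto\ell_z(\varphi))$ takes values in the rapidly decreasing functions on $[G_1]$. By Proposition \ref{key}, $\mathcal D$ is therefore Schwartz in $x$ and rapidly decreasing in $z$, jointly. We rewrite \eqref{basicid} as
\[
\cP_{V_1}(z_{\mathsf A}\varphi)=\mathcal D(0,z)+|z|^{-1}\int_\A\mathcal D(x,z)\,dx+\Theta[\mathcal D(\cdot,z)](z),
\]
where
\[
\Theta[\phi](z):=\sum_{\xi\in F^\times}\phi(\xi z)-|z|^{-1}\int_\A\phi(x)\,dx .
\]
This splits $\mathcal M$ as $\mathcal M_0+\mathcal M_1+\mathcal M_2$. Since $z_{\mathsf A}=z\cdot(z^{-1}I_n)_{\mathsf B}$, we have for every $s_0$
\begin{equation}\label{ellz}
\ell_z(\varphi)\,\omega(z)|z|^{m(s-\frac n2)}=\omega\omega_\Pi(z)|z|^{s_1}\int_{[U_n]}f'(uz^{-1})\psi^{-1}(u)\,du .
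\end{equation}

Let $\ell(\varphi)$ be the function $\sigma\mapsto\cJ_{\wt\sigma}(f')$. By Proposition \ref{spec} and Lemma \ref{decay}, $\ell$ is a continuous map from $\Pi^{K^S}$ to $L^1$, for either of the measures $d\sigma/\cL(\sigma)$ and $d_{\omega\omega_\Pi}\sigma/\cL(\sigma)$. It is $V_4$-equivariant over $F_S$. Hence $(\cT\ell)(\varphi)$ is an $L^1$-valued Schwartz function. By \eqref{unfold} and Fubini's theorem, its value at $x$ is
\begin{equation}\label{Tell}
\sigma\mapsto L^S(s_0,\wt\Pi\times\sigma)\,\Phi(x;\sigma,s_0).
\end{equation}
We extend it to $x\in\A$ by the factor $\prod_{v\notin S}1_{\mathfrak o_v}$. Note that $\cT$ commutes with continuous linear maps of the target space.

For $j=0,1$, take $s_0=(ms-j)/n$, so that $s_1=j$. By \eqref{ellz} and \eqref{spec2},
\[
\int_{[G_1]}\ell_z(\varphi)\,\omega(z)|z|^{m(s-\frac n2)-j}d^\times z=\int_{\omega_\sigma=\omega\omega_\Pi}\ell(\varphi)(\sigma)\,\frac{d_{\omega\omega_\Pi}\sigma}{\cL(\sigma)} .
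\]
Apply $\cT$ to both sides. Then set $x=0$ if $j=0$, and integrate over $x$ if $j=1$. This identifies $\mathcal M_0$ and $\mathcal M_1$ with the first two terms of \eqref{mainid}.

For $\mathcal M_2$, take any $s_0$ with $0<\re s_1<1$. By \eqref{ellz}, \eqref{spec1} and \eqref{Tell},
\[
\mathcal D(x,z)\,\omega(z)|z|^{m(s-\frac n2)}=\frac1\rho\int\chi_\sigma(z)|z|^{s_1}L^S(s_0,\wt\Pi\times\sigma)\,\Phi(x;\sigma,s_0)\,\frac{d\sigma}{\cL(\sigma)} .
\]
For a Schwartz function $\phi$ with values in a Banach space, Poisson summation gives $\|\Theta[\phi](z)\|\ll\min(1,|z|^{-1})$. We apply this to \eqref{Tell}. It shows that the double integral over $z$ and $\sigma$ representing $\mathcal M_2$ converges absolutely. By Tate's theory, in the strip $0<\re s_1<1$,
\[
\int_{[G_1]}\Theta[\Phi(\cdot\,;\sigma,s_0)](z)\,\chi_\sigma(z)|z|^{s_1}\,d^\times z=L^S(s_1,\chi_\sigma)\,H^\vee(\sigma;s_0,s).
\]
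So $\mathcal M_2$ is the third term of \eqref{mainid}.

If $\re s_1>1$, we use $\sum_{\xi\ne0}\phi(\xi z)$ in place of $\Theta[\phi](z)$. It is $O_A(|z|^{-1}(1+|z|)^{-A})$, so the same argument applies and $\mathcal M_1$ does not occur. This proves Theorem \ref{main}.\qed

\subsection{The Even Case}

Jana--Nunes \cite[\S1]{JN} asked for a $GL(2n)\times GL(n)$ version of the Blomer--Li--Miller formula \cite{BLM} with $\Pi$ cuspidal. Our argument gives one, and no Fourier expansion in $\xi$ is needed.

\begin{prop}\label{even}
Let $\Pi$ be unitary cuspidal on $G_{2n}(\A)$, and let $\omega,S,W_v$ be as in Theorem \ref{main}. Delete the first row and column from $Y$ and $Y'$ in \eqref{tYY}. For $\pi,\sigma$ on $G_n$, define $H_v$ by the formula in \eqref{Hdef}, and put
\[
H_v^\natural(\sigma;s):=\int_{Y'}\int_YJ_{\wt\sigma}\Big(W_v\big(\sm{I_n&\\&h}yy'\big)|\det h|^{\frac n2-s}\Big)dy\,dy' .
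\]
Then for all $s\in\C$,
\[
\int_{\omega_\pi=\omega}\frac{L^S(s,\Pi\times\pi)}{\cL(\pi)}H(\pi;s)\,d_\omega\pi=\int_{\omega_\sigma=\omega\omega_\Pi}\frac{L^S(s,\wt\Pi\times\sigma)}{\cL(\sigma)}H^\natural(\sigma;s)\,d_{\omega\omega_\Pi}\sigma .
\]
\end{prop}

\begin{proof}
Let $\mathsf A$ and $\mathsf B$ be the two halves of $(1,\dots,2n)$. Then $V(\mathsf A,(0,1,\dots,n-1))=V(\mathsf B,(0,1,\dots,n-1))$. Two applications of Lemma \ref{exch}, together with $\dim Y=\dim Y'$, give
\[
\cP_{V(\mathsf A,0)}(z_{\mathsf A}\varphi)=\int_{Y'(F_S)}\int_{Y(F_S)}\cP_{V(\mathsf B,n-1)}(z_{\mathsf A}yy'\varphi)\,dy\,dy' .
\]
Integrate against $\omega(z)|z|^{n(s-n/2)}$, and expand the two sides as we did $\mathcal M$ and $\mathcal M_0$.
\end{proof}

\section{Explication of the Integral Transform}\label{expl}

We work over $k=F_v$, drop the subscript $v$, and put $\theta=\theta(\Pi)$.

\subsection{Convergence of the Kernel}

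\begin{lem}\label{gam}
Let $\varrho$ be generic unitary on $G_d$, and fix $a$ with $\re a>\theta(\varrho)$. For some $B$ and all $\tau\in\wh G_n$,
\[
\gamma(a,\varrho\times\tau,\psi)^{-1}\ll C(\varrho)^BC(\tau)^{d(\re a-\frac12)},
\]
uniformly for tempered $\varrho$. Moreover, $\int_{\wh G_n}C(\tau)^{-n-\epsilon}d\tau<\infty$ for every $\epsilon>0$.
\end{lem}

\begin{proof}
The $\gamma$-factor is multiplicative, and the exponents of $\varrho$, counted with multiplicity, sum to zero. So we may assume that $\varrho$ is a discrete series. At an archimedean place, the bound is Stirling's formula.

At a finite place, $L(a,\varrho\times\tau)/L(1-a,\wt\varrho\times\wt\tau)$ is bounded. It remains to see that the conductor exponents satisfy $c(\varrho\times\tau)=d\,c(\tau)+O(1+c(\varrho))$. An indecomposable summand $\tau_i$ of the Langlands parameter of $\tau$ whose slope exceeds that of $\varrho$ has $c(\varrho\times\tau_i)=d\,c(\tau_i)$. For the other summands, both sides are $O(1+c(\varrho))$.

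At an archimedean place, the Plancherel density is $O(C(\tau)^{n-1})$, and $C(\tau)^{-1-\epsilon}$ is integrable over the discrete and continuous parameters. At a finite place, every $\tau$ with $c(\tau)\le j$ has a $K_1(\mathfrak p^j)$-fixed vector \cite{JPSS1}. Such $\tau$ have measure at most $\vol(K_1(\mathfrak p^j))^{-1}\ll(\mathrm N\mathfrak p)^{nj}$. This proves the last assertion.
\end{proof}

Recall that $\gamma(\kappa,\Pi\times\tau,\psi)=\gamma(1-\kappa,\wt\Pi\times\wt\tau,\psi^{-1})^{-1}$, and note that
\[
N(\tfrac12-\kappa)+m(\kappa-s-\tfrac12)+n(\kappa+s_0-\tfrac32)=-n-s_1 .
\]
Under \eqref{range}, the integrand of \eqref{Kdef} is thus $\ll C(\pi)^BC(\tau)^{-n-\re s_1}$. For $\re s_1>0$, the kernel converges absolutely, is continuous in $\pi$, and is $O(C(\pi)^B)$.

\subsection{Factorization of the Transform}

In blocks $(1,n,n)$, put
\[
\nu=\sm{1&&\\&I&-I\\&&I},\qquad \epsilon_*=\sm{1&&\\&I&\\&&-I},\qquad w_*=\sm{1&&\\&&I\\&I&}.
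\]
For $h\in G_n$, define
\[
f_1(h)=\int_{k^n}W\big(\diag\big(\sm{0&h\\1&x},I_n\big)\big)\psi(-x_1)\,dx,\qquad
f_2(h)=\int W\big(\sm{I_m&\\&h}\bar n'_{n-1}(x')w_*\nu\big)\,dx',
\]
\[
F_1=f_1|\det|^{\kappa-\frac m2},\qquad F_2=f_2|\det|^{\kappa-1+\frac m2},\qquad F_3(h)=\psi\big((h^{-1})_{n1}\big)f_2(h)|\det h|^{\frac m2-s_0}.
\]

\begin{lem}\label{fact}
Let $\theta<\kappa<1-\theta$ and $\re s_0>\theta+\theta(\sigma)$. Then $F_1,F_2,F_3$ are tame, and
\begin{equation}\label{factid}
J_\tau(F_2)=\gamma(\kappa,\Pi\times\tau,\psi)J_\tau(F_1)\quad(\tau\in\wh G_n),\qquad \Phi(1;\sigma,s_0)=\omega_\sigma(-1)J_{\wt\sigma}(F_3).
\end{equation}
\end{lem}

\begin{proof}
Put $W_1=\diag(w_{m,n}^{-1},I_n)\nu W$, so that $w_{N,n}W_1=w_*\nu W$. Since
\[
W(\diag(g,I_n)\nu)=\psi(-g_{m2})W(\diag(g,I_n)),
\]
the functions $f_1$ and $f_2$ are the inner integrals on the two sides of \eqref{FE} for $W_1$, with $(d,r,j,j')=(N,n,1,n-1)$.

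Apply Lemma \ref{exch}(a) to the maps $W\mapsto W(\diag(\cdot,I_m))$ and $W\mapsto W(\diag(I_m,\cdot))$. They are equivariant for $V^\circ((1,\dots,n),0)$ and $V^\circ(\mathsf B,n)$ respectively, and we exchange each with the constant profile $1$. It follows that the integrals $f_1,f_2$ converge absolutely in the Fr\'echet spaces defined by the bounds \eqref{gauge} for these restrictions and their derivatives. So $F_1$ and $F_2$ are tame. The derivatives of $\psi((h^{-1})_{n1})$ are polynomially bounded in $\|h^{-1}e_1\|$, in which $f_2$ decays rapidly. So $F_3$ is tame too. As $N-1$ is even, \eqref{FE} gives the first identity.

For the second, we use $t(1)=\nu\epsilon_*w_*\nu$. For $y\in Y$,
\[
y\nu=\sm{1&&\\&(I-y)^{-1}&\\&&I-y}\sm{1&&\\&I&y-I\\&&I}\sm{1&&\\&I&\\&y^*&I},\qquad y^*=(I-y)^{-1}y .
\]
The product of the first two factors is $u\nu_0$, with $u\in V_4$ and $\nu_0=I-E_{mN}$. The two diagonal blocks contribute opposite amounts to the character, so $\psi(u)=1$. The map $y\mapsto y^*$ is a measure-preserving bijection of $Y$. Also, $\nu$ commutes with $Y'$, and $\epsilon_*$ normalizes $Y$. Therefore
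\[
\Phi(1;\sigma,s_0)=\int_{Y'}\int_Y\lambda_{\sigma,s_0}\big(\nu_0\epsilon_*\,y\,(w_*y'w_*)\,w_*\nu W\big)\,dy\,dy' .
\]
The positions of $Y$ and $w_*Y'w_*$ together are all $(b_j,a_i)$ with $i\ge3$. These are the positions of $\bar n'_{n-1}$. Finally,
\[
W(\diag(I_m,h)\nu_0)=\psi\big(-(h^{-1})_{n1}\big)W(\diag(I_m,h)).
\]
Hence $\Phi(1;\sigma,s_0)=J_{\wt\sigma}(F_3(-h))=\omega_\sigma(-1)J_{\wt\sigma}(F_3)$.
\end{proof}

\subsection{Proof of Theorem \ref{kernel}}

Put $a=\kappa-s$ and $b=\kappa+s_0-1$. The conditions \eqref{range} imply those of Lemma \ref{fact}, and $0<\re a<1$. The function $f(g)=W(\diag(g,I_n))|\det g|^{s-n/2}$ is tame, and $f_\pi(1)=H(\pi;s)$.

\smallskip\noindent\textbf{Step 1: From $f$ to $F_1$.} Let $\tau\in\wh G_n$, $W'\in\cW(\tau,\psi^{-1})$ and $u(x)=\sm{1&x\\&I_n}$. Then
\[
\int F_1W'=\int_{k^n}\mathcal I(x)\psi(-x_1)\,dx,\qquad \mathcal I(x):=\int f\big(\sm{h&\\&1}w_{m,n}^{-1}u(x)\big)W'(h)|\det h|^{a-\frac12}dh .
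\]
The function $\mathcal I$ is Schwartz, by the proof of Lemma \ref{fact}. Insert \eqref{planch} for $f$, and apply \eqref{FE} with $(d,r)=(m,n)$ to each $f_\pi$. By \eqref{gauge} and Lemma \ref{gam}, all integrals converge absolutely for $0<\re a<1$. We obtain
\[
\mathcal I(x)=\omega_\tau(-1)^n\int\mathcal B(h)W'(h)\psi(xh^{-1}e_1)|\det h|^{a-\frac12}dh,\qquad
\mathcal B(h):=\int_{\wh G_m}\frac{f_\pi(\diag(1,h))}{\gamma(a,\wt\pi\times\tau,\psi)}\,d\pi .
\]
By \eqref{fibre}, $\mathcal I$ is the Fourier transform of an integrable function of $\eta=h^{-1}e_1$ which is continuous for $\eta\ne0$. Fourier inversion at $\eta=e_1$ gives
\[
\int F_1W'=\omega_\tau(-1)^n\int_{U_n\bs Q_n}\mathcal B(q)W'(q)|\det q|^{a+\frac12}dq .
\]
Compare this with \eqref{char}. As $W'|_{Q_n}$ can be any test function, $(F_1)_\tau=\omega_\tau(-1)^n\mathcal B|\det|^{a+1/2}$ on $Q_n$. At the identity, this says
\begin{equation}\label{step1}
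J_\tau(F_1)=\omega_\tau(-1)^n\int_{\wh G_m}\frac{H(\pi;s)}{\gamma(a,\wt\pi\times\tau,\psi)}\,d\pi .
\end{equation}

\smallskip\noindent\textbf{Step 2: From $F_2$ to $F_3$.} We have $F_3(h)=\psi((h^{-1})_{n1})F_2(h)|\det h|^{-b}$. Let $\phi_j\ge0$ be test functions on $k^n$ of mass one whose supports shrink to $e_n$. Then $|\wh\phi_j|\le1$ and $\wh\phi_j(h^{-1}e_1)\to\psi((h^{-1})_{n1})$. For $W'\in\cW(\wt\sigma,\psi^{-1})$, dominated convergence, \eqref{planch} and \eqref{FE2} give
\begin{align*}
\int F_3W'&=\lim_j\int F_2(h)W'(h)\wh\phi_j(h^{-1}e_1)|\det h|^{-b}dh\\
&=\omega_\sigma(-1)^{n-1}\lim_j\int_{\wh G_n}\gamma(1-b,\wt\tau\times\wt\sigma,\psi)\int(F_2)_\tau(h)W'(h)\phi_j(e_nh)|\det h|^{1-b}dh\,d\tau\\
&=\omega_\sigma(-1)^{n-1}\int_{\wh G_n}\gamma(1-b,\wt\tau\times\wt\sigma,\psi)\int_{U_n\bs P_n}(F_2)_\tau(p)W'(p)|\det p|^{-b}dp\,d\tau .
\end{align*}
The last line uses \eqref{fibre}. The integrals converge absolutely because $\theta(\sigma)<\re b<1-\theta(\sigma)$ and $(F_2)_\tau$ decays rapidly in $\tau$. Comparing with \eqref{char} as in Step 1, we find
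\begin{equation}\label{step2}
J_{\wt\sigma}(F_3)=\omega_\sigma(-1)^{n-1}\int_{\wh G_n}\gamma(1-b,\wt\tau\times\wt\sigma,\psi)J_\tau(F_2)\,d\tau .
\end{equation}

\smallskip\noindent\textbf{Step 3: Conclusion.} Combine \eqref{factid}, \eqref{step1} and \eqref{step2}. The signs are absorbed by
\[
(\omega_\sigma\omega_\tau)(-1)^n\gamma(1-b,\wt\tau\times\wt\sigma,\psi)=\gamma(1-b,\wt\tau\times\wt\sigma,\psi^{-1})=\gamma(b,\sigma\times\tau,\psi)^{-1}.
\]
Now replace $W$ by $W_z:=|z|^{m(s-n/2)}z_{\mathsf A}W$. This multiplies $H(\pi;s)$ by $\omega_\pi(z)^{-1}$. We also have
\[
\lambda_{\sigma,s_0}\circ z_{\mathsf A}=\omega_\Pi\omega_\sigma^{-1}(z)|z|^{n(\frac m2-s_0)}\lambda_{\sigma,s_0}.
\]
So by \eqref{centre}, the value $\Phi(1;\sigma,s_0)$ is replaced by the left side of the resulting identity
\begin{equation}\label{allz}
\omega_\Pi\omega_\sigma^{-1}(z)|z|^{s_1}\Phi(z;\sigma,s_0)=\int_{\wh G_n}\frac{\gamma(\kappa,\Pi\times\tau,\psi)}{\gamma(b,\sigma\times\tau,\psi)}\int_{\wh G_m}\frac{H(\pi;s)\,\omega_\pi(z)^{-1}}{\gamma(a,\wt\pi\times\tau,\psi)}\,d\pi\,d\tau .
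\end{equation}
For $\re s_1>0$, the double integral converges absolutely. It is then the Fourier transform of the continuous integrable function $\omega\mapsto\int H(\pi;s)\cK(\pi,\sigma)d_\omega\pi$. The left side is integrable on $k^\times$. Fourier inversion gives Theorem \ref{kernel}.\qed

\begin{rem}\label{nontemp}
The iterated formula \eqref{allz} does not require $\re s_1>0$. For every generic unitary $\sigma$, it holds for $s_0$ in a nonempty open strip. By continuation in $s_0$, the function $H(\cdot\,;\frac12)$ on $\wh G_m$ therefore determines $\Phi$, and with it all three dual weights, without any condition on $\theta(\Pi)+\theta(\sigma)$.
\end{rem}

\subsection{Proof of Theorem \ref{isom}}

\begin{lem}\label{schur}
Let $M$ be $P_r$ or $Q_r$. Let $T_1,T_2$ be $U_r$-equivariant linear maps from an $M$-module to Hilbert spaces. Suppose that for every $\varphi$, the maps $p\mapsto T_i(p\varphi)$ are continuous and
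\[
\int_{U_r\bs M}\|T_1(p\varphi)\|^2dp=\int_{U_r\bs M}\|T_2(p\varphi)\|^2dp<\infty .
\]
Then $\|T_1\varphi\|=\|T_2\varphi\|$ for every $\varphi$.
\end{lem}

\begin{proof}
By Mackey theory, $\mathcal H=L^2(U_r\bs M,\psi)$ is irreducible. The functions $p\mapsto T_i(p\varphi)$ therefore span a dense subspace of $\mathcal H\otimes\mathcal H_i$, for some closed subspace $\mathcal H_i$ of the target. The hypothesis gives an $M$-equivariant isometry between these two spaces. By Schur's lemma, it has the form $1\otimes\mathcal U$. So $T_2(p\varphi)=\mathcal UT_1(p\varphi)$ for almost all $p$, and by continuity for $p=1$.
\end{proof}

Take $s=s_0=\kappa=\frac12$ in Lemma \ref{fact}, and let $f$ and $W_z$ be as above. For tame $F'$ on $G_n$, put $\mathcal N(F')=\int_{\wh G_n}|J_\tau(F')|^2d\tau$. By \eqref{planch}, for $M=P_n$ or $Q_n$,
\begin{equation}\label{Nint}
\int_{U_n\bs M}\mathcal N(F'(\cdot\,p))\,dp=\int_{U_n\bs G_n}|F'|^2 .
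\end{equation}
The function $\psi((h^{-1})_{n1})$ has modulus one and is right $P_n$-invariant. So Lemma \ref{schur} gives $\mathcal N(F_3)=\mathcal N(F_2)$. Also $\mathcal N(F_2)=\mathcal N(F_1)$, as $|\gamma(\frac12,\Pi\times\tau,\psi)|=1$.

Put $T(W)(z,\sigma)=\omega_\Pi\omega_\sigma^{-1}(z)|z|^{1/2}\Phi(z;\sigma,\frac12)$. Apply Proposition \ref{key} with $\mathcal E=L^2(\wh G_n)$. It shows that $T$ is a continuous $U_m$-equivariant map into $L^1\cap L^2(k^\times;L^2(\wh G_n))$. By \eqref{factid} for $W_z$ and the previous paragraph,
\[
\|T(W)\|^2=\int_{k^\times}\mathcal N(F_1^z)\,d^\times z,\qquad F_1^z(h)=|\det h|^{-\frac12}\wh f(z,h,e_1),
\]
where $\wh f(z,h,\eta):=\int_{k^n}f\big(z\sm{0&h\\1&x}\big)\psi(-x\eta)\,dx$.

Let $g\in G_m$ act on $W$ by $|\det g|^{(1-n)/2}g_{\mathsf A}$, so that $f$ is translated on the right. For $g\in G_n$, the element $\diag(1,g)$ turns $F_1^z$ into
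\[
F_1^{z,g}(h)=|\det h|^{-\frac12}|\det g|^{-1}\wh f(z,hg,g^{-1}e_1).
\]
For $q\in Q_n$ we have $F_1^{z,qg}(h)=|\det q|^{-1/2}F_1^{z,g}(hq)$. Using \eqref{fibre}, \eqref{Nint} and the Plancherel formula on $k^n$, we get
\begin{align*}
\int_{U_m\bs Q_m}\|T(qW)\|^2dq&=\int_{k^\times}\int_{k^n}|\det g^\eta|\int_{U_n\bs G_n}|F_1^{z,g^\eta}(h)|^2\,dh\,d\eta\,d^\times z\\
&=\iiint|\wh f(z,h,\eta)|^2\,\frac{dh}{|\det h|}\,d\eta\,d^\times z=\int_{U_m\bs G_m}|f|^2 .
\end{align*}
By \eqref{planch}, the map $W\mapsto H(\cdot\,;\frac12)\in L^2(\wh G_m)$ satisfies the same identity. Lemma \ref{schur} now gives $\|T(W)\|^2=\int_{\wh G_m}|H(\pi;\frac12)|^2d\pi$.

Polarize this identity with $W_z$ and $W$, and apply the Parseval formula on $k^\times$. It follows that the two sides of Theorem \ref{isom}, as functions of $\omega$, have the same Fourier transform. Both are continuous and integrable in $\omega$, so they are equal.\qed

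\section{A Twisted Moment (Proof of Corollary \ref{cor})}\label{appl}

Take $S=\{\infty\}\cup\{p:p\mid q\}$. Fix $p^c\,\|\,q$, write $K_r=G_r(\Z_p)$, and let $W^0\in\cW(\Pi_p,\psi)$ be the normalized spherical vector. Put $\phi=\omega_p^{-1}1_{\Z_p^\times}$. Choose $\alpha$ with $\int\alpha(b)\psi(bx)db=\phi(x)$, and let
\[
W_p:=\int_{\Q_p}\alpha(b)\,e(b)W^0\,db .
\]

\subsection{The Dual Weight}

The element $e(b)$ commutes with $Y'$. By \eqref{heis} and the unramified case of Proposition \ref{key}, we get $\Phi_p(x)=\phi(x)\lambda_{\sigma,s_0}(W^0)$. This vanishes at $x=0$, and vanishes identically for ramified $\sigma$. For unramified $\sigma$, the spherical vector has squared norm $\vol(K_n)L_p(1,\sigma\times\wt\sigma)$, so
\begin{equation}\label{Hpdual}
H_p^\vee(\sigma;s_0,s)=(1-p^{-1})\frac{L_p(s_0,\wt\Pi\times\sigma)}{L_p(1,\sigma\times\wt\sigma)} .
\end{equation}

\subsection{The Spectral Weight}

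We have $H_p(\pi;s)=J_\pi(f)$, where
\[
f(g)=W^0(\diag(g,I_n))\,\phi(g_{m1})\,|\det g|^{s-\frac n2}.
\]
Let $K'\subset K_m$ be the subgroup of matrices with first column $\equiv{}^t(*,0,\dots,0)\bmod p^c$. The last row of $g$ is integral on the support of $f$. Hence $f(gk')=\omega_p(k'_{11})^{-1}f(g)$ for $k'\in K'$.

Let $\omega_\pi=\omega_p$. By newvector theory \cite{JPSS1}, $f_\pi=0$ unless $c(\pi)=c$. In that case $\pi=\omega_1\boxplus\pi_0$, with $\omega_1$ a character of conductor $p^c$ and $\pi_0$ unramified on $G_n$. Only one vector $W'$ contributes to \eqref{bessel}, namely the newvector of $\wt\pi$ composed with $\iota$. We normalize it by $W'(1)=1$. By \cite{Ma}, the newvector of $\pi$ satisfies
\begin{equation}\label{new}
W^{\rm new}(\diag(h,1))=|\det h|^{\frac12}W^0_{\pi_0}(h)1_{\Z_p^n}(e_nh),
\end{equation}
and similarly for $\wt\pi$. Thus $\|W'\|^2=\vol(K_n)L_p(1,\pi_0\times\wt\pi_0)$.

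The function $g\mapsto\int_{K_m}W'(gk')\phi(k'_{m1})dk'$ transforms like $W^{\rm new}$, so it equals $\beta W^{\rm new}$ for some constant $\beta$. The Iwasawa decomposition, \eqref{new} and Cauchy's identity then give $\int fW'=\beta L_p(s,\Pi\times\pi)$. The set of $k'\in K_m$ with $k'_{m1}$ a unit is $U_m(\Z_p)w_{m,n}^{-1}K'$, and it has volume $(1-p^{-1})\vol(K_n)$. Hence
\[
\beta=(1-p^{-1})\vol(K_n)\,W'(w_{m,n}^{-1}).
\]

Write $\varepsilon_p(\cdot)=\varepsilon(\frac12,\cdot,\psi^{-1})$. For unramified $\tau$ on $G_n$,
\[
\varepsilon(a,\pi\times\tau,\psi^{-1})=\varepsilon_p(\pi)^n\omega_\tau(p^c)p^{-nc(a-\frac12)}.
\]
By \eqref{FE} and \eqref{new}, the two right $K_n$-invariant functions
\[
h\mapsto W'(\diag(h,1)w_{m,n}^{-1}),\qquad h\mapsto\varepsilon_p(\pi)^{-n}W^{\rm new}(\diag(p^ch,1))
\]
have the same Rankin--Selberg integrals against every unramified $\tau$. They are therefore equal. At $h=1$ we get $W'(w_{m,n}^{-1})=\varepsilon_p(\pi)^{-n}p^{-nc/2}\omega_{\pi_0}(p^c)$. Since $\omega_1=\omega_p\omega_{\pi_0}^{-1}$, we have $\omega_{\pi_0}(p^c)=\varepsilon_p(\omega)/\varepsilon_p(\pi)$. Altogether,
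\begin{equation}\label{Hp}
H_p(\pi;s)=(1-p^{-1})\,p^{-nc/2}\,\frac{\varepsilon_p(\omega)}{\varepsilon_p(\pi)^{n+1}}\cdot\frac{L_p(s,\Pi\times\pi)}{L_p(1,\pi_0\times\wt\pi_0)} .
\end{equation}

The last denominator is $L_p(1,\pi\times\wt\pi)/\zeta_p(1)$, the factor of $\cL(\pi)$ at $p$. Substituting \eqref{Hpdual} and \eqref{Hp} in Theorem \ref{main} gives \eqref{corid}.

Now take $s_1=2$. Then $|L(s_1,\chi_\sigma)|\asymp1$, and the rest of the integrand on the right of \eqref{corid} depends on $\omega$ only through its parity. The integral converges absolutely, so it is bounded independently of $q$.\qed

\section{Notes}\label{notes}

\begin{rem}
We have assumed that $\Pi$ is cuspidal. For Eisenstein $\Pi$, Lemma \ref{decay} fails and the periods need to be regularized, which we have not done. We also obtain no formula for $GL(m+1)\times GL(m)$ with $m\ge3$. In that case the two unipotent groups of Section \ref{sketch} differ by $m-1$ dimensions, and a single Fourier expansion does not connect them.
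\end{rem}

\begin{rem}
We have worked with smooth vectors. The class $\mathcal C_\eta$ of \cite{Kw1} also allows test functions of finite regularity, and we have not tried to determine the least regularity needed here.
\end{rem}

\begin{thebibliography}{JPSS2}
\bibitem[Ar]{Ar} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).
\bibitem[BP1]{BP1} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, in Relative Trace Formulas, Springer, 2021.
\bibitem[BP2]{BP2} R. Beuzart-Plessis, \emph{Plancherel formula for $GL_n(F)\bs GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
\bibitem[BJN]{BJN} V. Blomer, S. Jana, P. Nelson, \emph{Local integral transforms and global spectral decomposition}, arXiv:2404.10692.
\bibitem[BLM]{BLM} V. Blomer, X. Li, S. D. Miller, \emph{A spectral reciprocity formula and non-vanishing for $L$-functions on $GL(4)\times GL(2)$}, arXiv:1705.04344.
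\bibitem[Co]{Co} J. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $GL_n$}, Fields Inst. Monogr. 20, 2004.
\bibitem[CI]{CI} J. B. Conrey, H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).
\bibitem[De]{De} A. Dey, \emph{Higgs branches of Argyres--Douglas theories as quiver varieties}, arXiv:2109.07493.
\bibitem[DJN]{DJN} J. Dobrowolski, S. Jana, R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.
\bibitem[FLO]{FLO} B. Feigon, E. Lapid, O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
\bibitem[GW]{GW} D. Gaiotto, E. Witten, \emph{S-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009).
\bibitem[GHLN]{GHLN} S. Ganguly, P. Humphries, Y. Lin, R. Nunes, \emph{Strong hybrid subconvexity for twisted selfdual $GL_3$ $L$-functions}, arXiv:2408.00596.
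\bibitem[GK]{GK} I. M. Gelfand, D. Kazhdan, \emph{Representations of the group $GL(n,K)$ where $K$ is a local field}, in Lie Groups and Their Representations, 1975.
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, \emph{The Descent Map from Automorphic Representations of $GL(n)$ to Classical Groups}, World Scientific, 2011.
\bibitem[HK]{HK} P. Humphries, R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.
\bibitem[J1]{J1} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009).
\bibitem[J2]{J2} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem[JPSS1]{JPSS1} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).
\bibitem[JPSS2]{JPSS2} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
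\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[JN]{JN} S. Jana, R. Nunes, \emph{Spectral reciprocity for $GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.
\bibitem[Kw1]{Kw1} C.-H. Kwan, \emph{Spectral moment formulae for $GL(3)\times GL(2)$ $L$-functions I: the cuspidal case}, arXiv:2112.08568.
\bibitem[Kw2]{Kw2} C.-H. Kwan, \emph{Spectral moment formulae for $GL(3)\times GL(2)$ $L$-functions II: the Eisenstein case}, arXiv:2310.09419.
\bibitem[Kw3]{Kw3} C.-H. Kwan, \emph{Spectral moment formulae for $GL(3)\times GL(2)$ $L$-functions III: the twisted case}, arXiv:2311.15417.
\bibitem[Ma]{Ma} N. Matringe, \emph{Essential Whittaker functions for $GL(n)$}, Doc. Math. 18 (2013).
\bibitem[Mi]{Mi} X. Miao, \emph{Spectral reciprocity for the product of Rankin--Selberg $L$-functions}, arXiv:2110.11529.
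\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem[Mo]{Mo} Y. Motohashi, \emph{An explicit formula for the fourth power mean of the Riemann zeta-function}, Acta Math. 170 (1993).
\bibitem[Wa]{Wa} N. Wallach, \emph{Real Reductive Groups II}, Academic Press, 1992.
\bibitem[Wu]{Wu} H. Wu, \emph{On a generalization of Motohashi's formula}, arXiv:2310.08236.
\bibitem[Ya]{Ya} L. Yang, \emph{Spectral reciprocity: a Fourier-analytic approach}, arXiv:2512.03305.
\end{thebibliography}

\end{document}
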